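\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\len}{\operatorname{length}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The class of the supersingular locus]
{The Class of the Supersingular Locus\\ via Hermitian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

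\begin{abstract}
We give a short proof that the cycle class of the supersingular locus in a
toroidal compactification of $\A_g\otimes\FF_p$ is tautological, and we compute
it for all $g$ and $p$. It is an explicit polynomial in $p$ times the Schur
$Q$-polynomial $Q_{g,g-2,\ldots}$ in the Chern classes of the Hodge bundle.
For $g\le 4$ this $Q$-polynomial is the monomial in the formula of van der Geer
and Harashita. For $g\geq 5$ it is not proportional to that monomial, so their
formula has to be corrected.
\end{abstract}

\maketitle

\section{Introduction}

An abelian variety in characteristic $p>0$ is supersingular when all slopes of
its Dieudonn\'e module are $1/2$. In the moduli stack $\A_g\otimes\FF_p$ of
principally polarized abelian varieties of dimension $g$ the supersingular ones
form a closed substack $S_g$, which we take with its reduced structure. Li and
Oort \cite{L-O} showed that it has dimension $[g^2/4]$. For $g=1$ its cycle
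class is given by Deuring's mass formula, for $g=2$ by the formula for the
$p$-rank strata, and for $g=3$ by a calculation of Ekedahl and van der Geer,
see \cite{vdG}.

For general $g$, van der Geer and Harashita state in \cite[Theorem 1.1]{vdG-H}
that the class of $S_g$ on a Faltings-Chai compactification
$\tilde\A_g\otimes\FF_p$ is tautological, and that it is a polynomial in $p$
times $\lambda_g\lambda_{g-2}\lambda_{g-4}\cdots$. Here $\lambda_i=c_i(\EE)$
with $\EE$ the Hodge bundle. They leave the polynomial undetermined for
$g\geq5$.

We give a short proof of this theorem in a corrected form, and we find the
polynomial for every $g$. The correction cannot be avoided: \emph{for $g\geq5$
the monomial formula is false}, and the monomial must be replaced by a Pfaffian
of which it is the leading term. For $a>b\geq0$ put
$$
Q_{a,b}(\EE)=\lambda_a\lambda_b+2\sum_{i=1}^b(-1)^i\lambda_{a+i}\lambda_{b-i}\,.
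$$
For a partition $\mu$ with distinct parts, padded by a zero if its length is
odd, let $Q_\mu(\EE)$ be the Pfaffian of the alternating matrix with entries
$Q_{\mu_i,\mu_j}(\EE)$ for $i<j$. Throughout the paper
$$
\rho=(\rho_1,\rho_2,\ldots)=(g,g-2,g-4,\ldots)
$$
is the partition with last part $1$ or $2$.

\begin{theorem}\label{main}
For every $g\geq1$ and every prime $p$ the class of $S_g$ in
$\CH^*_\QQ(\tilde\A_g\otimes\FF_p)$ is tautological. It equals
$$
[S_g]=f_g(p)\,Q_\rho(\EE)\,,
$$
where
$$
f_g(p)=\prod_i\prod_{m=1}^{\rho_i}(p^m-1)\ \prod_{i<j}
\frac{p^{\rho_i+\rho_j}-1}{p^{\rho_i-\rho_j}-1}
$$
is a polynomial in $p$ with integer coefficients.
\end{theorem}

The proof goes as follows. A polarized Dieudonn\'e module can be presented by a
matrix that is Hermitian for the involution exchanging $F$ and $V$. If the
$a$-number is $1$ a $1\times1$ matrix suffices, and supersingularity says that
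its entry has no terms of degree less than $g$ in $F$ and $V$. This condition
has a universal class on the spaces of Hermitian matrices. The class vanishes
on modules that are too small, and this forces it to be a multiple of $Q_\rho$.
The multiple is read off from the $1\times1$ matrices, where the locus is a
linear subspace. Thus we need neither the normal forms, the chain of
intermediate loci and the push-downs from flag strata that are used in
\cite{vdG-H} for general $g$, nor the models of irreducible components and the
mass formulas that are used there for $g=3,4$.

\begin{theorem}\label{small}
For $g\le5$ we have
$$
[S_g]=\begin{cases}
(p-1)\,\lambda_1 & g=1,\\
(p-1)(p^2-1)\,\lambda_2 & g=2,\\
(p-1)^2(p^3-1)(p^4-1)\,\lambda_3\lambda_1 & g=3,\\
(p-1)^2(p^2-1)(p^3-1)(p^4-1)(p^6-1)\,\lambda_4\lambda_2 & g=4,\\
f_5(p)\,(\lambda_5\lambda_3\lambda_1-2\lambda_5\lambda_4) & g=5,
\end{cases}
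$$
with $f_5(p)=(p-1)^3(p^3-1)^2(p^4-1)(p^5-1)(p^6-1)(p^8-1)$. For no $g\geq5$ and
no $p$ is $[S_g]$ a multiple of $\lambda_g\lambda_{g-2}\lambda_{g-4}\cdots$.
\end{theorem}

For $g\le3$ these are the known formulas. For $g=4$ our coefficient is $p+1$
times that of \cite[Theorem 1.2]{vdG-H}; see Remark \ref{compare}.

Several of the ideas come from earlier work. The treatment of $S_g$ as a
degeneracy locus, starting from its points of $a$-number $1$, is the approach
of \cite{vdG-H}. That such a point is governed by one equation in $F$ and $V$,
and that the Newton strata near it are linear in display coordinates, is due to
Oort \cite{Oort}; Proposition \ref{transversal} is a first-order variant, using
the deformations of Norman \cite{Norman}. Chow rings of stacks of displays and
zips were computed by Brokemper \cite{Brokemper} and applied to tautological
classes in \cite{W-Z,vdG-L}. To determine a universal class by its vanishing on
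test families is the method of Pragacz \cite{P88} and Rim\'anyi \cite{Rimanyi}.

\section{The moduli space and its tautological ring}\label{prelim}

All Chow groups have rational coefficients. We work over $k=\overline\FF_p$,
which is allowed because base change from $\FF_p$ to $k$ is injective on them.
From now on $\A_g$ and $\tilde\A_g$ denote the stacks over $k$. We use the
following three facts about them.

\begin{enumerate}
\item[(A1)] The points of $a$-number $1$ are dense in $S_g$
\cite[4.9]{L-O}.
\item[(A2)] The de Rham bundle extends to a symplectic bundle $\HH$ on
$\tilde\A_g$ containing $\EE$ as a Lagrangian subbundle, and Frobenius $F$ maps
$(\HH/\EE)^{(p)}$ isomorphically onto a Lagrangian subbundle of $\HH$; see
\cite[Section 5]{E-vdG} and \cite[Section 2.4]{vdG-L}.
\item[(A3)] To a $p$-divisible group over a $k$-algebra one can associate a
display in the sense of \cite{Zink}, functorially and compatibly with base
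change and duality. This gives an equivalence between infinitesimal
$p$-divisible groups and nilpotent displays
\cite[Proposition 2.1, Remark 2.3, Theorem C]{Lau}.
\end{enumerate}

We also use standard intersection theory \cite{Fulton,Vistoli,E-G,Brion}. If
$\varphi:X'\to X$ is an equivariant morphism of smooth varieties or
Deligne-Mumford stacks, a class on a closed invariant subset $Z\subset X$ has a
functorial pullback supported on $\varphi^{-1}(Z)$. The pullback of $[Z]$ is
the class of the reduced inverse image if $\varphi$ is transversal to the
smooth locus of $Z$ on a dense subset of $\varphi^{-1}(Z)$. An \emph{affine
tower} is a composition of torsors under vector bundles; pullback along it is
an isomorphism of Chow groups. For the torus $T_n=\GG_m^n$ we let $x_i$ be the
first Chern class of the representation $t\mapsto t_i$.

Next we recall Schur's $Q$-functions. Let $\Gamma$ be the $\QQ$-algebra of
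symmetric functions generated by the odd power sums $\pi_1,\pi_3,\ldots$, and
put
$$
q(u)=\sum_i q_iu^i=\prod_a\frac{1+x_au}{1-x_au}
=\exp\Big(2\sum_{m\text{ odd}}\pi_m\frac{u^m}{m}\Big).
$$
If $s(u)=1+s_1u+\cdots$ is a series over a commutative $\QQ$-algebra with
$s(u)s(-u)=1$, there is a unique homomorphism on $\Gamma$ sending $q(u)$ to
$s(u)$. We write it as $\phi\mapsto\phi[s]$. For a strict partition $\mu$, that
is, one with distinct parts, define $Q_\mu\in\Gamma$ as in the introduction
with $q_i$ in place of $\lambda_i$. The $Q_\mu$ form a basis of $\Gamma$. Write
$\nu\prec\mu$ if $\mu_1\geq\nu_1\geq\mu_2\geq\nu_2\geq\cdots$. The branching
rule and the Pieri rule say that
\begin{align}
Q_\mu\Big[q(u)\frac{1+yu}{1-yu}\Big]
&=\sum_{\nu\prec\mu}b_{\mu\nu}\,y^{|\mu|-|\nu|}\,Q_\nu\,,\label{branching}\\
q_r\,Q_\nu&=\sum_{\mu\succ\nu,\ |\mu|=|\nu|+r}b'_{\mu\nu}\,Q_\mu\,,\label{pieri}
\end{align}
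where the sums run over strict partitions and all $b_{\mu\nu}$, $b'_{\mu\nu}$
are positive. For all this see \cite[Ch.\ III, \S\S5 and 8]{Macdonald}.

For $h\geq0$ let $R_h=\Gamma/(q_i:i>h)$, and let $\lambda(u)=\sum\lambda_iu^i$
be the image of $q(u)$. This is the Chow ring of the Lagrangian Grassmannian
$\mathrm{LG}_h$. In it $Q_\mu$ vanishes if $\mu_1>h$, and the other $Q_\mu$ form
a basis, the Schubert basis \cite[Section 6]{P91}. Setting
$\lambda(u)=\prod(1+x_iu)$ identifies $R_h$ with the ring of symmetric elements
of
$$
B_h=\QQ[x_1,\ldots,x_h]/(\text{elementary symmetric functions of }
x_1^2,\ldots,x_h^2)\,.
$$
The tautological ring of $\tilde\A_g$ is isomorphic to $R_g$ by \cite{vdG};
this will be needed only for the last assertion of Theorem \ref{small}.

\begin{lemma}\label{characterization}
Let $\phi\in\Gamma$ be homogeneous of degree $|\rho|$. Suppose that
$$
\phi\Big[\lambda(u)\prod_{a=1}^j\frac{1+y_au}{1-y_au}\Big]=0
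\quad\text{in } R_h[y_1,\ldots,y_j]
$$
for all $h,j\geq0$ with $h+2j=g-1$. Then $\phi$ is a multiple of $Q_\rho$.
\end{lemma}

\begin{proof}
Fix $h$ and $j$, and compute the image of $Q_\mu$ by applying
\eqref{branching} $j$ times. Every $Q_\nu$ that occurs has
$\nu_1\geq\mu_{j+1}$, so the image is zero if $\mu_{j+1}>h$. If
$\mu_{j+1}\le h$, its leading term for the lexicographic order on monomials in
$y_1,\ldots,y_j$ is a positive multiple of
$$
y_1^{\mu_1}\cdots y_j^{\mu_j}\,Q_{(\mu_{j+1},\mu_{j+2},\ldots)}\,.
$$
These leading terms are linearly independent, hence so are these images.
Therefore every $Q_\mu$ occurring in $\phi$ has
$\mu_{j+1}\geq h+1=\rho_{j+1}$. This holds for all parts of $\rho$, and
$|\mu|=|\rho|$, so $\mu=\rho$.
\end{proof}

\section{Hermitian matrices over the Dieudonn\'e ring}

For a $k$-algebra $R$ let $\D(R)$ be the subring of the Cartier ring generated
by $W(R)$, $F$ and $V$, see \cite[Ch.\ IV]{Zink-Cartier}. Its elements have
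unique expansions $\sum_{i,j\geq0}V^i[a_{ij}]F^j$ with $a_{ij}\in R$ and
$|i-j|$ bounded, and $W(R)$ consists of the sums with $i=j$. We have
\begin{equation}\label{product}
V^i[a]F^j\cdot V^{i'}[b]F^{j'}=V^{i+i'}[a^{p^{i'}}b^{p^j}]F^{j+j'},
\end{equation}
and $[a]+[b]=[a+b]$ if $ab=0$. The ring $\D(k)$ is the Dieudonn\'e ring. The
rule $(V^i[a]F^j)^*=V^j[a]F^i$ defines an anti-involution of $\D(R)$; for a
matrix, $*$ includes transposition.

The sums over $i+j\geq r$ form a two-sided ideal $\I_r$, and $\D_r=\D/\I_r$ is
a ring scheme whose underlying scheme is the affine space with coordinates
$a_{ij}$, $i+j<r$. A bar denotes reduction modulo $\I_1$. A square matrix
$\alpha$ over $\D_r$ is invertible if and only if $\bar\alpha$ is.

The \emph{order} of $f\in\D_r(k)$ is the largest $m\le r$ with $f\in\I_m$. By
\eqref{product} the graded ring of $\D(k)$ is a skew polynomial ring, hence a
domain. So if $f$ has order $m$, then $\D_r(k)f\cong\D_{r-m}(k)$ and
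\begin{equation}\label{cyclic}
\len\big(\D_r(k)/\D_r(k)f\big)=r+(r-1)+\cdots+(r-m+1)\,.
\end{equation}

We fix $N=g^2$, so that $N\geq g$ and $N>\binom g2$. For an $n\times n$ matrix
$\alpha$ over $\D_N(k)$ let $M_\alpha$ be the cokernel of the map
$v\mapsto v\alpha$ on row vectors, and let $\ell(\alpha)$ be its length. We
write $\alpha\sim\alpha'$ if $\alpha'=U\alpha U'$ with $U,U'$ invertible.

\begin{definition}
The matrix $\alpha$ is \emph{special} if $\alpha\sim\diag(f,1,\ldots,1)$ with
$f\in\I_g$.
\end{definition}

If $\bar\alpha$ has corank $1$, row and column operations give
$\alpha\sim\diag(f,1,\ldots,1)$ for some $f$. It follows that $\alpha$ is
special if and only if $M_\alpha/\I_gM_\alpha\cong\D_g(k)$. In particular the
condition depends only on $M_\alpha$.

\begin{lemma}\label{length}
On the closure of the set of special matrices we have
$\ell(\alpha)\geq gN-\binom g2>(g-1)N$.
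\end{lemma}

\begin{proof}
For special $\alpha$ this follows from \eqref{cyclic}, so it suffices to show
that $\ell$ is upper semicontinuous. The kernel of $v\mapsto v\alpha$ also has
length $\ell(\alpha)$. It is a closed subgroup of $\D_N^n$, and its dimension
equals its length, as one sees by filtering $\D_N^n$ by monomial submodules
with simple quotients $\GG_a$. The fibre dimension of a group scheme of finite
type is upper semicontinuous.
\end{proof}

Let $H_n$ be the scheme of $n\times n$ matrices $f$ over $\D_N$ with $f^*=f$.
It is an affine space: the entries above the diagonal are arbitrary, and those
on the diagonal satisfy $a_{ij}=a_{ji}$. The torus $T_n$ acts by
$f\mapsto[t]f[t]$, where $[t]=\diag([t_1],\ldots,[t_n])$. By \eqref{product}
the action is linear in these coordinates. Let $Z_n\subset H_n$ be the closure
of the set of special matrices.

\begin{proposition}\label{hermitian}
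The variety $Z_n$ is smooth of codimension $|\rho|$ at every special matrix.
There is an element $z\in\Gamma$, homogeneous of degree $|\rho|$, such that
$[Z_n]=z(x_1,\ldots,x_n)$ in $\CH^*_{T_n}(H_n)=\QQ[x_1,\ldots,x_n]$ for all
$n$. In one variable
\begin{equation}\label{weights}
z(x)=x^{|\rho|}\prod_{0\le i\le j,\ i+j<g}(p^i+p^j)\,.
\end{equation}
\end{proposition}

\begin{proof}
The subvariety $Z_1$ is given by $a_{ij}=0$ for $i\le j$ and $i+j<g$. For fixed
$i$ these are $g-2i=\rho_{i+1}$ coordinates, and $a_{ij}$ has weight
$p^i+p^j$. This gives the case $n=1$ and the product in \eqref{weights}.

Write $f\in H_{n+m}$ in blocks, and consider the open set where the
$m\times m$ block $f_{22}$ is invertible. On it the Schur complement
$$
f'=f_{11}-f_{12}f_{22}^{-1}f_{21}\in H_n
$$
is an equivariant function of $f$, and $(f',f_{12},f_{22})$ is a system of
coordinates. As $f\sim f'\oplus1$, the variety $Z_{n+m}$ is given there by the
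condition $f'\in Z_n$. A symmetric matrix of corank $1$ over $k$ has an
invertible principal submatrix of size one less. So near a special matrix $Z_n$
is the inverse image of $Z_1$ under a smooth map, which proves the first
assertion.

The polynomial $z_n=[Z_n]$ is symmetric, since permutation matrices preserve
$Z_n$. Pulling back along $f\mapsto f\oplus(1)$ and
$f\mapsto f\oplus\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$,
which are equivariant for the subtori $t_{n+1}=1$ and $t_{n+1}t_{n+2}=1$, we
get
$$
z_{n+1}(x_1,\ldots,x_n,0)=z_n\,,\qquad z_{n+2}(x_1,\ldots,x_n,y,-y)=z_n\,.
$$
By the first identity the $z_n$ define a symmetric function $z$. By the second,
$z$ does not change when we adjoin variables $y_1,-y_1,\ldots,y_m,-y_m$. This
operation fixes the odd power sums and adds algebraically independent
quantities to $\pi_2,\ldots,\pi_{2m}$. Hence $z$ involves only odd power sums
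(cf.\ \cite{P91}).
\end{proof}

\section{Lagrangian pairs}

A display gives a Hermitian matrix only after the choice of a chart. We
therefore glue copies of $H_n$ to a Lagrangian Grassmannian over $\D_N$.

A \emph{Lagrangian pair} is a pair $(\alpha,\beta)$ of $n\times n$ matrices
over $\D_N$ such that $\alpha\beta^*=\beta\alpha^*$ and the $n\times2n$ matrix
$(\bar\alpha,\bar\beta)$ has rank $n$. Let $L_n$ be the space of such pairs
modulo left multiplication by invertible matrices, with $T_n$ acting by
$(\alpha,\beta)\mapsto(\alpha[t],\beta[t]^{-1})$. Taking the row space of
$(\bar\alpha,\bar\beta)$ gives an equivariant map $L_n\to\mathrm{LG}_n$.

For $I\subset\{1,\ldots,n\}$ define a new Lagrangian pair $(\alpha^I,\beta^I)$
by replacing the $l$th columns $(\alpha_l,\beta_l)$ by $(-\beta_l,\alpha_l)$
for all $l\notin I$. The condition that $\beta^I$ be invertible defines the
inverse image of one of the $2^n$ standard charts that cover $\mathrm{LG}_n$,
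and $f=(\beta^I)^{-1}\alpha^I$ identifies this inverse image with $H_n$. So
$L_n$ is a smooth variety, locally over $\mathrm{LG}_n$ a product with an
affine space. If we normalize by $\beta^I=1$, the $l$th column of $\alpha$ is
that of $f$ for $l\in I$ and the $l$th unit vector for $l\notin I$. Hence
\begin{equation}\label{chart}
\alpha\sim f_I\oplus1\,,
\end{equation}
where $f_I$ is the principal submatrix of $f$ indexed by $I$.

Let $Z\subset L_n$ be the closure of the locus where $\alpha$ is special. By
\eqref{chart} it is given in the chart $I$ by $f_I\in Z_{\#I}$. So it is smooth
of codimension $|\rho|$ wherever $\alpha$ is special. Moreover, \eqref{chart}
and the Schur complement make sense over any $k$-algebra. Thus a
$k[\epsilon]$-valued point of $Z$ with special reduction, where
$\epsilon^2=0$, satisfies
\begin{equation}\label{tangent}
\alpha\sim\diag(0,1,\ldots,1)\quad\text{over }\D_g(k[\epsilon])\,.
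\end{equation}

Let $\mathcal U$ be the pullback to $L_n$ of the tautological subbundle on
$\mathrm{LG}_n$, let $c_u(\mathcal U)$ be its equivariant Chern polynomial, and
put
$$
\chi(u)=\prod_{l=1}^n(1+x_lu)\big/c_u(\mathcal U)\,.
$$
Since $\mathcal U$ is Lagrangian we have
$c_u(\mathcal U)c_{-u}(\mathcal U)=\prod(1-x_l^2u^2)$, so $\chi(u)\chi(-u)=1$.

\begin{proposition}\label{lagrangian}
We have $[Z]=z[\chi]$ in $\CH^*_{T_n}(L_n)$.
\end{proposition}

\begin{proof}
Every equivariant class on $L_n$ is pulled back from $\mathrm{LG}_n$, by
\cite[Proposition 1.9]{Fulton}. An equivariant class on the smooth projective
variety $\mathrm{LG}_n$ is determined by its restrictions to the fixed points
\cite[Section 3]{Brion}. So it suffices to compare the two sides at the origins
of the charts of $L_n$. At the origin of the chart $I$ the class $[Z]$
restricts to $z(x_l:l\in I)$, by Proposition \ref{hermitian}. The Chern roots
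of $\mathcal U$ at this point are $-x_l$ for $l\in I$ and $x_l$ for
$l\notin I$. So $\chi(u)$ restricts to $\prod_{l\in I}(1+x_lu)/(1-x_lu)$, and
$z[\chi]$ restricts to $z(x_l:l\in I)$ as well.
\end{proof}

\section{Displays and their Dieudonn\'e modules}

For $h\geq0$ let $G_h$ be the smooth variety with $G_h(R)=\Sp_{2h}(W_N(R))$. We
write its points in $h\times h$ blocks as
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, so that
$ab^\top$ and $cd^\top$ are symmetric and $ad^\top-bc^\top=1$.

A lift of $\gamma\in G_h(k)$ to $\Sp_{2h}(W(k))$ defines a Dieudonn\'e module
$M$. It has a basis consisting of two columns $e,e'$ of $h$ vectors each, with
\begin{equation}\label{display}
Fe=ae+be'\,,\qquad V^{-1}e'=ce+de'\,.
\end{equation}
The vectors $e$ give a basis of $M/VM$. Put
$$
\alpha(\gamma)=\begin{pmatrix}F-a&-b\\-Vc&1-Vd\end{pmatrix},\qquad
\beta(\gamma)=\begin{pmatrix}0&-a\\1&-Vc\end{pmatrix}.
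$$
The rows of $\alpha(\gamma)$ are the relations \eqref{display}, and they
present $M$ over $\D(k)$. Indeed, in the module that they present, the
$W(k)$-span of $e,e'$ is stable under $F$ and $V$, because $Fe'=p(ce+de')$,
$V(ae+be')=pe$ and $\gamma$ is invertible. So this module has $2h$ generators
over $W(k)$, and its surjection onto $M$ is an isomorphism. In particular
$M_{\alpha(\gamma)}=M/\I_NM$.

Let $\tau=V^{-1}F=F^2/p$ and $M_r=M+\tau M+\cdots+\tau^rM\subset M[1/p]$. Then
$\I_rM=V^rM_r$, so
\begin{equation}\label{hilbert}
\len(M/\I_rM)=hr-\len(M_r/M)\,.
\end{equation}

\begin{lemma}\label{criterion}
Let $h=g$. If $\ell(\alpha(\gamma))>(g-1)N$, then $M$ is supersingular. If $M$
is supersingular of $a$-number $1$, then $\alpha(\gamma)$ is special.
\end{lemma}

\begin{proof}
In the first case \eqref{hilbert} gives $\len(M_N/M)<N$, so $M_r=M_{r+1}$ for
some $r$. Then the lattice $M_r$ is stable under $F^2/p$, so all slopes are at
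least $1/2$. Their mean is $1/2$, so they all equal $1/2$.

In the second case $M$ is contained in a $\tau$-stable lattice, so
$\len(M_r/M)$ is bounded. Choose $r\geq N$ larger than this bound. As the
$a$-number is $1$, the matrix $\bar\alpha(\gamma)$ has corank $1$, and
$M/\I_rM\cong\D_r(k)/\D_r(k)f$ for some $f$. By \eqref{hilbert} this module has
length greater than $(g-1)r$. By \eqref{cyclic} the order of $f$ is then at
least $g$.
\end{proof}

Over any $k$-algebra the symplectic relations give
$$
\alpha(\gamma)\beta(\gamma)^*=
\begin{pmatrix}ba^\top&ad^\top F-a\\
Vda^\top-a^\top&Vdc^\top F-Vc-c^\top F\end{pmatrix},
$$
which is Hermitian. Also $(\bar\alpha,\bar\beta)$ has rank $2h$, because
$(\bar a,\bar b)$ has rank $h$. So we obtain a morphism
$$
\iota:G_h\to L_{2h}\,,\qquad\gamma\mapsto(\alpha(\gamma),\beta(\gamma))\,.
$$
For $t\in T_h$ put $\theta=\diag([t],[t]^{-1})$, and let $t$ act on $G_h$ by
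$\gamma\mapsto\theta^p\gamma\theta^{-1}$. This is the effect of replacing
$(e,e')$ by $([t]e,[t]^{-1}e')$. By \eqref{product} it changes $(\alpha,\beta)$
into
\begin{equation}\label{equivariance}
\eta\cdot(\alpha\theta^{-1},\beta\theta)\,,\qquad
\eta=\diag([t]^p,[t]^{-1})\,.
\end{equation}
So $\iota$ is equivariant for the homomorphism $T_h\to T_{2h}$,
$t\mapsto(t^{-1},t)$.

\begin{lemma}\label{chow}
We have $\CH^*_{T_h}(G_h)=\CH^*_{T_h}(\Sp_{2h})=B_h$ and
$\iota^*\chi(u)=\lambda(pu)/\lambda(u)$.
\end{lemma}

\begin{proof}
The first assertion is proved as in \cite{Brokemper}. The reduction
$G_h\to\Sp_{2h}$ is an affine tower. For the action of $T_h\times T_h$ by left
and right translation, the Chow ring of $\Sp_{2h}$ is the $T_h$-equivariant
Chow ring of its flag variety. This is $\QQ[x',x]/(P(x')-P(x))$, where $P$ runs
through the elementary symmetric functions of the squares. Passing to a
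subtorus divides out the characters that are trivial on it. Here this means
setting $x'=px$, and the relations become $(p^{\deg P}-1)P(x)=0$.

By \eqref{equivariance} the Chern roots of $\iota^*\mathcal U$ are the weights
of $\eta^{-1}$, namely $-px_i$ and $x_i$. Hence
$$
\iota^*\chi(u)=\prod_{i=1}^h\frac{(1-x_iu)(1+x_iu)}{(1-px_iu)(1+x_iu)}
=\frac{\lambda(-u)}{\lambda(-pu)}=\frac{\lambda(pu)}{\lambda(u)}\,.
$$
\end{proof}

We now define
$$
\phi=z\big[q(pu)/q(u)\big]\in\Gamma\,.
$$
It is homogeneous of degree $|\rho|$, and Proposition \ref{lagrangian} and
Lemma \ref{chow} give
\begin{equation}\label{pullback}
\iota^*[Z]=\phi[\lambda]\,.
\end{equation}

\begin{proposition}\label{shape}
The element $\phi$ is a rational multiple of $Q_\rho$.
\end{proposition}

\begin{proof}
The Hermitian matrix
$\kappa=\left(\begin{smallmatrix}0&F\\V&0\end{smallmatrix}\right)$ has
$\ell(\kappa)=2N$ by \eqref{cyclic}. The point $(\kappa,1)$ of $L_2$ is fixed
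by the subtorus $\{(t^p,t^{-1})\}$ of $T_2$. If $y$ is the class of the
character $t$, the restriction of $\chi(u)$ to this point is
$$
\frac{1+pyu}{1-pyu}\Big/\frac{1+yu}{1-yu}\,.
$$
Let $h+2j=g-1$, and consider the morphism
$$
G_h\to L_{2h+2j}\,,\qquad
\gamma\mapsto\big(\alpha(\gamma)\oplus\kappa^{\oplus j},\
\beta(\gamma)\oplus1\big)\,.
$$
It is equivariant for $T_h\times\GG_m^j$, where the second factor acts
trivially on $G_h$. On its image we have $\ell\le hN+2jN=(g-1)N$ by
\eqref{hilbert}. By Lemma \ref{length} the image does not meet $Z$, so the
pullback of $[Z]$ is zero. On the other hand $\chi$ is multiplicative for
direct sums, so by Proposition \ref{lagrangian} and Lemma \ref{chow} this
pullback is
$$
\phi\Big[\lambda(u)\prod_{a=1}^j\frac{1+y_au}{1-y_au}\Big]
\in R_h[y_1,\ldots,y_j]\subset B_h[y_1,\ldots,y_j]\,.
$$
Now apply Lemma \ref{characterization}.
\end{proof}

\section{The cycle class of $S_g$}

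In this section we transfer \eqref{pullback} to the moduli space.

\begin{theorem}\label{transfer}
In $\CH^*(\tilde\A_g)$ we have $[S_g]=\phi[\lambda]$, where
$\lambda(u)=c_u(\EE)$.
\end{theorem}

We first describe the set-up. Let $(P,P_1,F,V^{-1})$ be the display of a
principally polarized abelian scheme over $R$, as in (A3). The polarization
identifies $P\otimes_{W(R)}R$ with $\HH$, compatibly with $F$, and $P_1$ is the
inverse image of $\EE$. It also gives a perfect pairing on $P$, such that
$\langle v,w\rangle$ is the Verschiebung of $\langle V^{-1}v,V^{-1}w\rangle$
for $v,w\in P_1$. The pairing is alternating, also for $p=2$, because it is
antisymmetric and $W(R)$ has no $p$-torsion for a smooth chart of $\A_g$.

Let $Y\to\A_g$ parametrize the symplectic bases $(e,e')$ of
$P\otimes W_{N+1}(R)$ such that $e'$ reduces to a basis of $\EE$. Then
$(Fe,V^{-1}e')$ is a symplectic basis of $P\otimes W_N(R)$, so \eqref{display}
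defines a $T_g$-equivariant morphism $\gamma:Y\to G_g$. The linear forms
$\langle e_i,\cdot\rangle$ identify the pullback of $\EE$ with the standard
representation of $T_g$, so its Chern roots are $x_1,\ldots,x_g$.

Let $\mathcal F\to\tilde\A_g$ be the bundle of complete flags in $\EE$. Then
$[Y/T_g]$ is an affine tower over $\mathcal F|_{\A_g}$: one splits the flag,
chooses a Lagrangian complement of $\EE$, and lifts one Witt coordinate at a
time. In particular $Y$ is smooth over $\A_g$.

\begin{proposition}\label{transversal}
The inverse image of $Z$ under $\iota\circ\gamma:Y\to L_{2g}$ is $Y|_{S_g}$.
At the points of $a$-number $1$ of this inverse image the morphism is
transversal to $Z$.
\end{proposition}

\begin{proof}
By Lemmas \ref{length} and \ref{criterion} the inverse image is contained in
$Y|_{S_g}$ and contains its points of $a$-number $1$. It is closed, so the
first assertion follows from (A1).

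Take a supersingular point of $a$-number $1$, lift its basis to $W(k)$, and let
$\gamma_0,\alpha_0,\beta_0$ be its matrices. Then $\alpha_0$ is special, so $Z$
is smooth of codimension $|\rho|$ at $\iota(\gamma_0)$. For a symmetric
$g\times g$ matrix $\delta$ over $k$ put
$$
\Delta=\begin{pmatrix}0&0\\ [\epsilon\delta]&0\end{pmatrix},\qquad
\gamma_\delta=\gamma_0(1+\Delta)\in\Sp_{2g}(W(k[\epsilon]))\,,
$$
with Teichm\"uller lifts taken entry by entry. The matrix $\gamma_\delta$
defines a deformation of the nilpotent display together with its pairing. By
(A3) and the Serre-Tate theorem it comes from a tangent vector of $Y$. So it
suffices to show that the linear space of those $\delta$ for which
$\iota(\gamma_\delta)$ is tangent to $Z$ has codimension at least $|\rho|$.

We compute over $\D_g$. There $\alpha_0\sim\diag(0,1,\ldots,1)$, so there is a
row $v=(v_1,v_2)$ with $v\alpha_0=0$ and $\bar v\neq0$. Put $w=(v\beta_0)^*$.
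Then $\bar w\ne0$, since $(\bar\alpha_0,\bar\beta_0)$ has rank $2g$, and
$$
\alpha_0w=\alpha_0\beta_0^*v^*=\beta_0(v\alpha_0)^*=0\,.
$$
The shape of $\beta_0$ shows that the upper half of $w$ is $w_1=v_2^*$. Write
the $l$th entry of $w_1$ modulo $V\D_g(k)$ as
$\sum_{j=0}^{g-1}[\omega_{lj}]F^j$. Sending the basis $(e,e')$ to the entries
of $w$ defines a surjection $M\to\D_g(k)$. As $e$ spans $M/VM$, the entries of
$w_1$ span $\D_g(k)/V\D_g(k)$. Hence the $g\times g$ matrix
$\omega=(\omega_{lj})$ is invertible.

From $\alpha(\gamma)=\diag(F,1)-\diag(1,V)\gamma$ we get
$$
\alpha(\gamma_\delta)(1-\Delta)=\alpha_0-\Delta\,.
$$
Suppose that $\iota(\gamma_\delta)$ is tangent to $Z$. By \eqref{tangent} we
can lift $w$ to a column $\tilde w$ over $\D_g(k[\epsilon])$ with
$(\alpha_0-\Delta)\tilde w=0$. Multiplying by $v$ gives $v\Delta\tilde w=0$. By
\eqref{product} the kernel of $\D_g(k[\epsilon])\to\D_g(k)$ has square zero,
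and $F[\epsilon]=[\epsilon]V=0$. Therefore
$$
0=v\Delta w=w_1^*[\epsilon\delta]w_1
=\sum_{i+j<g}V^i\big[\epsilon\,(\omega^\top\delta\,\omega)_{ij}\big]F^j\,.
$$
So the entries of the symmetric matrix $\omega^\top\delta\,\omega$ with
$0\le i\le j$ and $i+j<g$ vanish. These are $|\rho|$ independent linear
conditions on $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Over $\A_g$ the formula follows from \eqref{pullback} and Proposition
\ref{transversal}. To obtain it on $\tilde\A_g$ we keep track of supports.

Let $\tilde Y\to\tilde\A_g$ parametrize the triples $(e,e',e'')$ such that $e'$
is a basis of $\EE$ and both $(e,e')$ and $(Fe,e'')$ are symplectic bases of
$\HH$. Let $T_g$ act by $(te,t^{-1}e',t^{-p}e'')$. By (A2) the stack
$[\tilde Y/T_g]$ is an affine tower over $\mathcal F$. Expressing the second
basis in the first gives a morphism $\tilde\gamma$ in the equivariant
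commutative diagram
$$
\begin{CD}
Y @>{\gamma}>> G_g\\
@VVV @VVV\\
\tilde Y @>{\tilde\gamma}>> \Sp_{2g}
\end{CD}
$$
whose left arrow is the reduction of $(e,e',V^{-1}e')$.

Let $K\subset\Sp_{2g}$ be the closed set where the $p$-linear map with matrix
$a$ is nilpotent. On $\tilde Y$ this map is $F$ acting on $\HH/\EE$, that is,
the $p$th power operation on the Lie algebra of the universal semi-abelian
variety. It is not nilpotent if there is a toric part. So
$\tilde\gamma^{-1}(K)=\tilde Y|_{V_0}$, where $V_0\subset\A_g$ is the locus of
$p$-rank zero.

By Lemmas \ref{length} and \ref{criterion} the set $\iota^{-1}(Z)$ lies over
$K$. Since $G_g\to\Sp_{2g}$ is an affine tower, $\iota^*[Z]$, viewed as a class
on the inverse image of $K$, is the pullback of a class
$\xi\in\CH^{T_g}_*(K)$. By \eqref{pullback} the image of $\xi$ in
$\CH^*_{T_g}(\Sp_{2g})$ is $\phi[\lambda]$. The two affine towers over
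$\mathcal F|_{V_0}$ give isomorphisms
$$
\CH_*(\mathcal F|_{V_0})\xrightarrow{\sim}\CH^{T_g}_*(\tilde Y|_{V_0})
\xrightarrow{\sim}\CH^{T_g}_*(Y|_{V_0})\,.
$$
By the diagram and Proposition \ref{transversal} the second one sends
$\tilde\gamma^*\xi$ to $[Y|_{S_g}]$. Hence
$\tilde\gamma^*\xi=[\tilde Y|_{S_g}]$. Forgetting supports we find
$[\mathcal F|_{S_g}]=\phi[\lambda]$ in
$\CH^*_{T_g}(\tilde Y)=\CH^*(\mathcal F)$. Pullback to a flag bundle is
injective, so the theorem follows.
\end{proof}

\section{Determination of the factor}

By Proposition \ref{shape} and Theorem \ref{transfer} we have $\phi=C\,Q_\rho$
and $[S_g]=C\,Q_\rho(\EE)$ for some $C\in\QQ$. We find $C$ by evaluating at one
series. Let $s(u)=1+s_1u+\cdots\in\QQ[[u]]$ be defined by
$$
\frac{s(pu)}{s(u)}=\frac{1+u}{1-u}\,,\qquad\text{that is,}\qquad
s_n=\prod_{m=1}^n\frac{p^{m-1}+1}{p^m-1}\,.
$$
Its logarithm is odd, so $s(u)s(-u)=1$. The following evaluation is a form of
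an identity of Kawanaka \cite{Kawanaka}; see \cite{Rosengren}, and \cite{I-W}
for a proof by Pfaffians. We include the short argument.

\begin{lemma}\label{evaluation}
For every strict partition $\mu$ we have
$$
Q_\mu[s]=\prod_is_{\mu_i}\prod_{i<j}
\frac{p^{\mu_i}-p^{\mu_j}}{p^{\mu_i+\mu_j}-1}\,.
$$
\end{lemma}

\begin{proof}
The $Q_{a,b}$ are determined by $Q_{a,0}=q_a$ and the recursion
$$
q_aq_b-Q_{a,b}=q_{a+1}q_{b-1}+Q_{a+1,b-1}\,.
$$
The asserted values are correct for $b=0$, and with them both sides of the
recursion become $s_as_{b-1}(p^a+1)(p^{b-1}+1)/(p^{a+b}-1)$. This proves the
case of at most two parts. For the general case put
$v_i=(p^{\mu_i}-1)/(p^{\mu_i}+1)$, so that
$$
\frac{p^{\mu_i}-p^{\mu_j}}{p^{\mu_i+\mu_j}-1}=\frac{v_i-v_j}{v_i+v_j}\,,
$$
and apply Schur's identity
$\operatorname{Pf}\big(\frac{v_i-v_j}{v_i+v_j}\big)
=\prod_{i<j}\frac{v_i-v_j}{v_i+v_j}$, see \cite[Ch.\ III, \S8]{Macdonald}.
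\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the definitions of $\phi$ and $s$, the number $\phi[s]$ is the value of $z$
at the single variable $x=1$. So \eqref{weights} gives
$$
\phi[s]=\prod_i\Big(p^{(i-1)\rho_i}\prod_{m=1}^{\rho_i}(p^{m-1}+1)\Big)\,,
$$
while Lemma \ref{evaluation} gives
$$
Q_\rho[s]=\prod_i\Big(p^{(i-1)\rho_i}\prod_{m=1}^{\rho_i}
\frac{p^{m-1}+1}{p^m-1}\Big)
\prod_{i<j}\frac{p^{\rho_i-\rho_j}-1}{p^{\rho_i+\rho_j}-1}\,.
$$
The quotient is $C=f_g(p)$. For fixed $i$ the numbers $\rho_i-\rho_j$ with
$j>i$ are distinct elements of $\{1,\ldots,\rho_i\}$. So all denominators in
$f_g(p)$ cancel, and it is a product of factors $p^m-1$ with exponents
independent of $p$.
\end{proof}

\section{Comparison with the monomial formula}

\begin{proof}[Proof of Theorem \ref{small}]
We have $\lambda_i=0$ for $i>g$, hence $Q_{g,b}(\EE)=\lambda_g\lambda_b$. This
gives the cases $g\le4$. For $g=5$ we find in $R_5$
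$$
Q_{5,3,1}=Q_{5,3}\lambda_1-Q_{5,1}\lambda_3+\lambda_5Q_{3,1}
=\lambda_5(\lambda_3\lambda_1-2\lambda_4)\,.
$$
For $g\geq5$ let $\rho'$ be obtained from $\rho$ by replacing the last two
parts $(3,1)$ by $(4)$ if $g$ is odd, and $(4,2)$ by $(5,1)$ if $g$ is even. It
is a strict partition with first part $g$. Let $\nu$ be $\rho$ without its last
part, so that $\nu\prec\rho'$. Multiply out $q_gq_{g-2}\cdots$ from the left by
\eqref{pieri}. All coefficients are non-negative, and $Q_\nu$ occurs before the
last step. So $Q_{\rho'}$ occurs in the product. Since the $Q_\mu(\EE)$ with
$\mu_1\le g$ form a basis of the tautological ring, the monomial
$\lambda_g\lambda_{g-2}\cdots$ and $Q_\rho(\EE)$ are linearly independent.
Finally $f_g(p)\neq0$.
\end{proof}

\begin{remark}\label{compare}
We indicate where we part with \cite{vdG-H}; nothing above depends on this
remark.

i) In \cite[Section 6]{vdG-H} the bundle maps whose zeros cut out $S_g$ are
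constructed over the locus of $a$-number $1$. Their Chern classes determine the
class of the closure of the zero locus only up to cycles supported on the locus
of $a$-number at least $2$.

ii) The coefficient for $g=4$ depends on the assertion
$c_2(Q_1)\cdot[\overline{D(\psi)}]=0$ in \cite[Section 17]{vdG-H}. In the
notation used there, $M_1\subset FM_3$ on the surface $\overline{D(\psi)}$. So
on this surface $Q_1$ is, up to Frobenius twist, an extension of $M_2/FM_3$ by
$FM_3/M_1$. By the equations $g_1=g_2=0$ of \cite[Section 10]{vdG-H}, the
classes of these line bundles are a negative and a positive multiple of the
hyperplane class of $\mathcal F_2$. As $\overline{D(\psi)}$ dominates
$\mathcal F_2$, the intersection number is not zero.
\end{remark}

\end{document}
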